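# The number of $S$-integral points on abelian varieties

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Let $A$ be an abelian variety of dimension $g$ over a number field $K$, let $D$ be an ample effective divisor on $A$, and let $S$ be a set of $s\ge1$ places of $K$. The set of $S$-integral points of $A\setminus D$ is finite. This is due to Siegel and Mahler for $g=1$ and to Faltings [8] in general.

For an elliptic curve over $\mathbb Q$ with known Mordell–Weil basis, the method of Pethő, Zimmer, Gebel and Herrmann [17] produces the complete list of these points. It is natural to ask how fast the list can grow with $S$. The classical upper bounds [7], [12], [20] are exponential in $s$, and so is the bound conjectured by Lang. After extensive computations, von Känel and Matschke [13] conjectured that in genus one the growth is polynomial in $s$, with an exponent depending only on the Mordell–Weil rank $r$.

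We prove a polynomial bound in every dimension. The number of $S$-integral points of $A\setminus D$ is at most $s^{r/2+g+o(1)}$, however large the primes in $S$ may be. If $A$ is simple, the exponent drops to $\max\{1,r/2\}$. For simple $A$ we also count the exceptions in Faltings' approximation theorem, with a bound that is best possible up to one logarithm. The results are unconditional. They bound the number of points, not their heights.

The proof belongs to the method of Mumford [15], Vojta [21] and Faltings [8], and follows Rémond [18] in combining two gap principles. Vojta's inequality is usually applied to points lying in a narrow cone. Here the auxiliary line bundle is built from the Gram matrix of arbitrary points. This removes the cones and keeps the number of variables independent of $s$.

The results are stated in Section 2 and proved in Section 3. Section 4 compares them with earlier estimates, and Section 5 contains an example.

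## 2 Notations and the Theorems

For a place $v$ of $K$, let $|\cdot|_v$ extend a standard absolute value of $\mathbb Q$, and put $n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Let $\lambda_{D,v}$ be the Néron function of $D$, normalized to have infimum $0$ on $A(\overline K_v)$. Put
$$h_D(P)=\sum_v n_v\lambda_{D,v}(P)\qquad(P\notin D).$$

We call a set $X\subset (A\setminus D)(K)$ *$S$-integral* if $\lambda_{D,v}$ is constant on $X$ for every $v\notin S$. At a finite place of good reduction, $\lambda_{D,v}(P)=0$ means that $P$ does not meet $D$ modulo $v$. Hence the points with $S$-integral coordinates on an affine model of $A\setminus D$ form an $(S\cup S_0)$-integral set, where the finite set $S_0$ depends only on the model.

Over $\overline K$, let $L$ be the fourth power of a symmetric line bundle numerically equivalent to $D$, and let $\hat h$ be its Néron–Tate height. Let $\ell\le g$ be the number of simple factors of $A$ over $\overline K$, counted with multiplicity. Put $h_A=\max\{1,h_{\rm Fal}(A)\}$, where $h_{\rm Fal}$ is the stable Faltings height. Finally, let $\Gamma\subset A(K)$ be a subgroup of rank at most $r$, where $r\geq1$, and put
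$$M=\#\{P\in\Gamma:\hat h(P)\le h_A\}.$$
In both theorems, $c$ depends only on $g$, $r$ and the intersection number $(D^g)$.

**Theorem 1** *Every $S$-integral set $X\subset\Gamma$ satisfies*
$$\#X\le c\,M\,s^{r/2+\ell}(\log 2s)^{2\ell-1}.$$

**Theorem 2** *Assume that $\Gamma\cap B$ is finite for every abelian subvariety $B\ne A$ over $\overline K$. This holds, for instance, if $A$ is geometrically simple.*

*(i) For every place $v$ and every $0<\varepsilon\le1$, the inequality*
$$n_v\lambda_{D,v}(P)\ge\varepsilon\,h_D(P)\tag{1}$$
*has at most $cM\varepsilon^{-r/2}\log(2/\varepsilon)$ solutions $P\in\Gamma\setminus D$.*

*(ii) Every $S$-integral set $X\subset\Gamma$ satisfies*
$$\#X\le cM\cdot\begin{cases}s&\text{if } r=1,\\ s(\log 2s)^2&\text{if } r=2,\\ s^{r/2}\log 2s&\text{if } r\ge3.\end{cases}$$

**Remarks**

1. For fixed $A$, $D$ and $K$, take $\Gamma=A(K)$. Then $M$ is a constant. The case $g=1$ proves the conjecture of von Känel and Matschke (Conjecture 2 in the introduction of [13]) with any exponent greater than $\max\{1,r/2\}$. It does so for every affine curve of genus one over every number field.

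2. The exponent in Theorem 2(i) cannot be lowered. Suppose that $\Gamma$ has rank $r$ and that $\lambda_{D,v}(P_0)>0$ for some $P_0\in\Gamma\setminus D$ and some finite $v$. Then $\lambda_{D,v}$ takes the same value on a coset of a subgroup of finite index, so (1) has $\gg\varepsilon^{-r/2}$ solutions as $\varepsilon\to0$.

3. The bounds do not depend on the height of $D$, on the primes in $S$, or on the values of $\lambda_{D,v}$ outside $S$. For given $g$, $r$ and $(D^g)$, the field and the abelian variety enter the constant only through $M$. Bounding $M$ uniformly is a problem of Lang–Silverman type, which we do not address.

4. Let $\mathbb ZP$ be Zariski dense in $A$. Only finitely many multiples of $P$ lie on $D$, and we discard them. By Theorem 2(ii), for large $N$ there are $\gg N$ primes modulo which one of $P,2P,\dots,NP$ meets $D$. This is an averaged Zsigmondy theorem for arbitrary ample divisors.

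## 3 Proof of the Theorems

The proof has three parts. We show that the good approximations to $D$ have their heights in few intervals (3.2). We then show that neighbouring approximations lie on few cosets (3.3). Finally we count (3.4). The tools are collected in 3.1.

The constants $c_1,c_2,\dots$ and all implied constants depend only on $g$, $r$ and $(D^g)$. We replace $K$ by $K(A[3])$, over which all abelian subvarieties are defined [19]. This multiplies $s$ by $O(1)$. We also replace $D$ by $4D$, so that $D$ is numerically equivalent to $L$. Sums over places are taken in any number field over which the objects concerned are defined.

We write $|P|=\hat h(P)^{1/2}$, a Euclidean norm on $A(\overline K)\otimes\mathbb R$. For a vector or polynomial $f$, we write $|f|_v$ for the largest absolute value of a coefficient and $h(f)=\sum n_v\log|f|_v$.

### 3.1 Auxiliary results.

The bundle $L$ embeds $A$ in $\mathbb P^n$ as a projectively normal variety, with $n\ll1$. Symmetric line bundles are rigidified at the origin and carry their canonical metrics $\|\cdot\|_v$. These are compatible with tensor products and with pull-back by homomorphisms. Up to additive constants, Néron functions are compatible with translations and with restriction to abelian subvarieties. See [2, §9.5].

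Put $m=2g(r+1)$ and let $\Sigma:A^m\to A$ be the sum. By the Cauchy–Schwarz inequality,
$$\mathcal N=(L^{m+1}\boxtimes\dots\boxtimes L^{m+1})\otimes\Sigma^*L^{-1}$$
is the fourth power of an ample bundle. It is therefore generated by global sections.

**Lemma 1** *There are a basis $X_0,\dots,X_n$ of $H^0(A,L)$, a family of $O(1)$ sections $\gamma_\alpha$ of $\mathcal N$, and numbers $\kappa_v\ge0$, almost all zero, with $\sum n_v\kappa_v\ll h_A$, such that the following holds.*

*(a) For all $v$, all points $z$ over $\overline K_v$ and all linear forms $F\ne0$ in the $X_k$, each of*
$$\log\max_k\|X_k(z)\|_v,\qquad \log\max_\alpha\|\gamma_\alpha(z)\|_v,\qquad \log\big(\sup\|F\|_v/|F|_v\big)$$
*has absolute value at most $\kappa_v$.*

*(b) Put $\lambda_{F,v}(z)=\log(\sup\|F\|_v/\|F(z)\|_v)$ and $N=n+g$. There is a multihomogeneous form $\Theta$ of degree $O(1)$, not identically zero on $A^N$, such that*
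$$\sum_v n_v\min_{0\le k\le N}\lambda_{F,v}(z_k)\ll h_A+\sum_k\hat h(z_k-z_0)$$
*for all $F$ and all algebraic points $z_k$ with $F(z_k)\ne0$ and $\Theta(z_1-z_0,\dots,z_N-z_0)\ne0$.*

**Proof:** First fix $(A,L)$. Part (a) is the usual comparison of metrics. For (b), consider
$$I=\{(F,z_0,\dots,z_N)\in\mathbb P^n\times A^{N+1}:F(z_0)=\dots=F(z_N)=0\}.$$
It has dimension $n+(N+1)(g-1)=Ng-1$. Hence its image in $A^N$ under the difference map lies in a hypersurface $\Theta=0$. By the Nullstellensatz, $\min_k\lambda_{F,v}(z_k)$ is at most a constant times the local height of $(z_k-z_0)_k$ with respect to this hypersurface, plus a term independent of $F$ and $z$ that vanishes for almost all $v$. Summation over $v$ gives (b).

It remains to prove uniformity. The pairs $(A,L)$ of given dimension and degree are the fibres of finitely many families over affine varieties $\mathcal T$, quasi-finite over the moduli space. The parameter $\tau\in\mathcal T$ of a fibre satisfies $h(1,\tau)\ll h_A$ [9, Ch. V, §4]. Make the above choices on a geometric generic fibre. The inequalities then follow from finitely many polynomial identities:

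- the quartic duplication formulae and a Nullstellensatz identity showing that they have no common zero, which give the first bound in (a) by Tate's telescoping sum;
- expressions of the $\gamma_\alpha\cdot\Sigma^*X_k$ as multihomogeneous forms, and a Nullstellensatz identity for these;
- the inverse of the coordinate matrix of $n+1$ linearly independent points;
- a complete system of subtraction formulae, with Nullstellensatz identities expressing its completeness and the vanishing of $\Theta$ on the image of $I$.

On a finite cover of a dense affine open subset of $\mathcal T$, all coefficients in these identities are regular functions and $\Theta$ is nonzero on each fibre. The height of the vector of these coefficients at $\tau$ is $O(1+h(1,\tau))$. This proves the lemma over the open subset. Noetherian induction finishes the proof. □

Since $D$ is numerically equivalent to $L$, it is the translate of a hyperplane section $F=0$ by some $Q\in A(\overline K)$. Then
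$$\lambda_{D,v}(P)=\lambda_{F,v}(P-Q),\qquad h_D(P)=\hat h(P-Q)+\beta,\tag{2}$$
where $\beta=\sum n_v\log\sup\|F\|_v=h(F)+O(h_A)$. We have $\beta\ge0$, because $h_D\ge0$ and the torsion points are Zariski dense.

For an irreducible $Y\subset\mathbb P^n$, let $h(Y)\ge0$ be its height in the sense of Faltings [8]. We use five further facts.

**(H1)** (Zhang [23].) The points of height at most $h(Y)+1$ are Zariski dense in $Y$. If the points of height at most $\mu$ are dense, then $h(Y)\ll(\mu+1)\deg Y$. In particular $h(A)\ll h_A$, by Lemma 1(a).

**(H2)** (Arithmetic Bézout theorem [4].) If a form $f$ does not vanish on $Y$, each component $Y'$ of $Y\cap\{f=0\}$ satisfies
$$\deg Y'\le\deg f\deg Y,\qquad h(Y')\ll\deg f\deg Y\,(1+h(f)+h(Y)).$$

**(H3)** In a standard affine chart meeting $Y$, choose among the coordinates a transcendence basis $t$ for $Y$. Let $x$ be another coordinate, and suppose $\deg Y\le\Delta$ with $\Delta\ge2$. The irreducible relation $f(t,x)=0$ on $Y$ has $\deg f\le\Delta$ and $h(f)\le\Delta^{O(1)}(1+h(Y))$. Indeed, $f$ spans the space of polynomials in $t,x$ of degree at most $\deg f$ that vanish at the points in (H1), so Cramer's rule applies.

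**(H4)** (Bombieri–Vaaler [2, §2.9].) Let a subspace of $K^p$ of dimension $q\ge1$ be cut out over $\overline K$ by linear forms of height at most $E$. Then it contains a nonzero vector of height at most $(p/q)(E+\log p)+c(K)$.

**(H5)** (Faltings' product theorem, in the form of Evertse [6, Corollary].) There is a constant $c_0$ with the following property. Let $G\ne0$ be a form of multidegree $(d_1,\dots,d_m)$ on $\prod\mathbb P^{u_i}$, where $1\le u_i\le g$. Suppose that its index at $(t_1,\dots,t_m)$, with weights $1/d_i$, exceeds $\theta\in(0,1/2]$, and that $d_i/d_{i+1}\ge\theta^{-c_0}$ for all $i<m$. Then some $t_i$ lies on an irreducible $Z\subsetneq\mathbb P^{u_i}$ with
$$\deg Z\le\theta^{-c_0},\qquad d_i\,h(Z)\le\theta^{-c_0}\big(h(G)+d_1+\dots+d_m\big).$$

### 3.2 Approximations of very different heights.

A *weight of mass $\varepsilon$* is a family $e=(e_v)$ of nonnegative numbers, almost all zero, with $\sum n_ve_v=\varepsilon$.

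**Proposition 1** *There is a constant $c_1$ with the following property. Let $e$ be a weight of mass $\varepsilon\in(0,1/2]$, let $F$ be a linear form, and put $R=\varepsilon^{-c_1}$. Let $P_1,\dots,P_m\in A(\overline K)$ generate a group of rank at most $r+1$, and put $h_i=\hat h(P_i)$. Then the following conditions cannot all hold:*
$$F(P_i)\ne0,\qquad\lambda_{F,v}(P_i)\ge e_vh_i\quad\text{for all }i,v,\tag{3}$$
$$h_1\ge R\,(h_A+h(F)),\qquad h_{i+1}\ge Rh_i\quad(i<m).\tag{4}$$

This follows from a descent step.

**Lemma 2** *There is a positive integer $c_2$ with the following property. Let $\Delta\ge1/\varepsilon$ be an integer, and assume (3) and (4) with some $R\ge\Delta^{c_2}$. Suppose that each $P_i$ lies on an irreducible $Y_i\subset A$ of dimension $u_i\ge1$ with*
$$\deg Y_i\le\Delta,\qquad h(Y_i)\le\Delta h_i/R.\tag{5}$$
*Then some $P_i$ lies on an irreducible $Y_i'\subsetneq Y_i$ that satisfies (5) with $\Delta^{c_2}$ in place of $\Delta$.*

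To deduce the Proposition, start with $Y_i=A$ and a suitable $\Delta\ll1/\varepsilon$. If $c_1$ is large, we may apply Lemma 2 until some $Y_i$ is the point $P_i$. This takes at most $mg$ steps. Then (5) gives $h_i\le\varepsilon^{-O(1)}h_i/R+O(h_A)$, with implied constants independent of $c_1$. For large $c_1$ this contradicts (4).

**Proof of Lemma 2.** Put $Y=\prod Y_i$ and $P=(P_1,\dots,P_m)$. Fix a number field over which all the data are defined. Scale $F$ so that one coefficient is $1$. By (H2), it suffices to find, for some $i$, a polynomial of degree $\Delta^{O(1)}$ and height at most $\Delta^{O(1)}h_i/R$ that vanishes at $P_i$ but not on $Y_i$.

Put
$$\eta=(c_4\varepsilon/\Delta)^2,\qquad \sigma=c_3\eta^{1/2}/\Delta.$$
The small constants $c_3$ and $c_4$ will be chosen in this order, and $c_2$ last. Both $\eta$ and $\sigma$ are at least $\Delta^{-O(1)}$. Let $T$ be a parameter tending to infinity. We call a quantity *negligible* if it is at most $\Delta^{O(1)}T/R+o(T)$.

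*Step 1: the line bundles.* Let $p_i=P_i/|P_i|$. Adjoin orthonormal vectors $o_1,\dots,o_m$ orthogonal to all $p_i$, and apply the Gram–Schmidt process, without normalizing, to the vectors $p_i+\sqrt\eta\,o_i$. We obtain real numbers $c_{ji}$ $(i\le j)$ with $c_{jj}=1$, and squared lengths
$$\delta_j=\Big|\sum_{i\le j}c_{ji}p_i\Big|^2+\eta\sum_{i\le j}c_{ji}^2\ \ge\ \eta.$$
The Gram matrix $\mathcal G$ of the $p_i$ has trace $m$ and rank at most $r+1$. Hence
$$\delta_1\cdots\delta_m=\det(\mathcal G+\eta I)\ll\eta^{m-r-1}.\tag{6}$$

Round $c_{ji}(h_j/h_i)^{1/2}$ towards zero to an integer $\nu_{ji}$, and put $\nu_{ji}=0$ for $i>j$. Define $\varphi_j:A^m\to A$ by $\varphi_j(z)=\sum_i\nu_{ji}z_i$. Then $\nu_{jj}=1$ and
$$|\varphi_j(P)|\le(\delta_jh_j)^{1/2}+\sum_{i<j}h_i^{1/2}.$$
Since we may assume $R\ge m^2/\eta$, we get
$$\hat h(\varphi_j(P))\le4\delta_jh_j,\qquad \nu_{ji}^2\le\frac{\delta_jh_j}{\eta h_i}.\tag{7}$$

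Put
$$a_j=\Big\lfloor\frac T{\delta_jh_j}\Big\rfloor,\quad d_i=\Big\lceil\frac{m(m+1)T}{\eta h_i}\Big\rceil,\quad \mathcal M=\bigotimes_j\varphi_j^*L^{a_j},\quad\mathcal L=L^{d_1}\boxtimes\dots\boxtimes L^{d_m}.$$
By (4) and (5), the quantities $d_ih_A$, $d_ih(F)$ and $d_ih(Y_i)$ are negligible. By (7), the integers $d_i'=d_i-(m+1)\sum_ja_j\nu_{ji}^2$ are nonnegative. The products
$$\prod_j\gamma_{\alpha_j}(\nu_{j1}z_1,\dots,\nu_{jm}z_m)^{a_j}\ \prod_iX_{k_i}(z_i)^{d_i'}$$
are therefore sections of $\mathcal L\otimes\mathcal M^{-1}$. There are $O(1)$ of them.

Put $\omega_v=2\kappa_v\sum d_i$. By Lemma 1(a), each of these sections has supremum norm at most $e^{\omega_v}$. Moreover, for each $v$ one of them, say $\gamma^{(v)}$, has $\|\gamma^{(v)}(P)\|_v\ge e^{-\omega_v}$. By the box principle there are a single section $\gamma$ and a set $\mathcal S$ of places such that
$$\gamma^{(v)}=\gamma\quad(v\in\mathcal S),\qquad\sum_{v\in\mathcal S}n_ve_v\gg\varepsilon.\tag{8}$$
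In particular $\gamma(P)\ne0$.

*Step 2: the auxiliary section.* Let $W$ be the space of forms of multidegree $(d_1,\dots,d_m)$ restricted to $Y$. Put $b_i=\lceil\sigma d_i\rceil$, and let $W_0\subset W$ be spanned by the products $F(z_i)^{b_i}\cdot(\text{monomial})$, $1\le i\le m$. The form $F$ is not a zero divisor in the homogeneous coordinate ring of $Y_i$. If $\chi_i$ is the Hilbert function of $Y_i$, then for large $T$
$$\dim W\le\prod_i2\Delta d_i^{u_i},\qquad \dim W/W_0=\prod_i\big(\chi_i(d_i)-\chi_i(d_i-b_i)\big)\le(2\Delta\sigma)^m\prod_id_i^{u_i}.$$

As $\nu_{jj}=1$, the point $\varphi_j(z)$ generates the function field of $Y_1\times\dots\times Y_j$ over that of $Y_1\times\dots\times Y_{j-1}$. Choose $u_j+1$ of its coordinates whose ratios form a transcendence basis of this extension. Take monomials of degree $a_j$ in these coordinates and multiply over $j$. The resulting sections of $\mathcal M$ are linearly independent on $Y$. By (6), their span $V$ satisfies
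$$\dim V\gg\prod_ja_j^{u_j}\gg\prod_j(\eta/\delta_j)^g\prod_jd_j^{u_j}\gg\eta^{m/2}\prod_jd_j^{u_j}.$$
Fix $c_3$ so small that $\dim W/W_0\le\frac12\dim V$.

By projective normality, multiplication by $\gamma$ embeds $V$ in $W$. Consider the linear equation
$$\gamma\psi=G\ \text{ on }Y,\qquad\psi\in V,\quad G\in W_0.\tag{9}$$
Write $\psi$ in the monomial basis of $V$, and write $G$ in a basis chosen from the given generators of $W_0$. There are at most $2\dim W$ unknowns. The solution space has dimension at least $\frac12\dim V\ge\Delta^{-O(1)}\dim W$.

By (H1), it is enough to impose (9) at the points $y\in Y$ with $\hat h(y_i)\le h(Y_i)+O(h_A)$. The coefficients of such a condition are values at $y$ of sections of $\mathcal L$ whose norms are at most $e^{O(\omega_v)}|F|_v^{d_1}$. Its height is thus at most
$$\sum_id_i\hat h(y_i)+O\Big(\sum_vn_v\omega_v\Big)+d_1h(F),$$
which is negligible. By (H4), equation (9) has a nonzero solution of negligible height. We scale it so that one coordinate is $1$. Both bases are linearly independent on $Y$, so neither $\psi$ nor $G$ vanishes identically on $Y$.

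*Step 3: local parameters.* For each $i$ take a standard affine chart containing $P_i$, with coordinate vector $x_i$. Choose a transcendence basis $t_i$ and the relations $f(t_i,x)=0$ as in (H3), each scaled to have a coefficient $1$. No derivative $\partial f/\partial x$ vanishes identically on $Y_i$. If one of them vanishes at $P_i$, it is the polynomial we are looking for. So assume that none does. Then $Y_i$ is smooth at $P_i$, with local parameters $t_i-t_i(P_i)$.

For such a relation $f$, put $C_v=|f|_v\max\{1,|x_i(P_i)|_v\}^\Delta$, with an extra factor $2^\Delta(\Delta+1)^n$ if $v\mid\infty$. This bounds the Taylor coefficients of $f$ at $P_i$, and the sum of their absolute values if $v\mid\infty$. Put
$$q_v=|\partial f/\partial x(P_i)|_v/C_v\le1.$$
For $v\mid\infty$, Rouché's theorem shows that the implicit function $x$ is analytic for $|t_i-t_i(P_i)|_v<q_v^2/8$, and that $|x-x(P_i)|_v\le1/2$ there. For finite $v$, Hensel's lemma gives the radius $q_v^2$ and the bound $|x-x(P_i)|_v<1$. Let $\rho_{iv}$ be the least of these radii over the relations $f$. By the product formula,
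$$\sum_vn_v\log(1/\rho_{iv})\le\Delta^{O(1)}h_i.\tag{17}$$

*Step 4: the index is large.* Expand $\psi$ on $Y$ at $P$ in these parameters. Among the multi-indices $k=(k_1,\dots,k_m)$ with nonzero coefficient, choose one for which $\theta=\sum|k_i|/d_i$ is least. We claim that
$$\theta\ge\Delta^{-O(1)}.\tag{10}$$
We may assume $\theta\le\sigma/2$, so that $|k_i|\le b_i/2$.

By minimality, the $k$-th coefficient is a well-defined nonzero element $\zeta$ of the fibre $\mathcal M_P$, and the $k$-th coefficient of $\gamma^{(v)}\psi$ is $\gamma^{(v)}(P)\zeta$. The product formula and (7) give
$$\sum_vn_v\log\|\zeta\|_v=-\sum_ja_j\hat h(\varphi_j(P))\ge-4mT.\tag{11}$$

Trivialize $\mathcal L$ by the affine charts. On the polydisc of Step 3, the quantity $\max\{1,|x_i|_v\}$ is constant if $v$ is finite, and stays within a factor $2$ of its value at $P_i$ otherwise. Cauchy's inequality for $\gamma^{(v)}\psi$, together with the bounds for $\gamma^{(v)}$ in Step 1, gives
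$$\log\|\zeta\|_v\le E_v+\sum_i|k_i|\log(1/\rho_{iv}),\tag{12}$$
where $\sum n_vE_v$ is negligible.

For $v\in\mathcal S$ we use instead the identity $\gamma\psi=G$. Each term of $G$ contains a factor $F(z_i)^{b_i}$. In the affine chart, expand it as
$$\sum_j\binom{b_i}jF(P_i)^{b_i-j}\big(F(z_i)-F(P_i)\big)^j.$$
Only the terms with $j\le|k_i|\le b_i/2$ contribute to the $k$-th coefficient. By (3) and Lemma 1(a),
$$|F(P_i)|_v\le |F|_v\max\{1,|x_i(P_i)|_v\}\exp(2\kappa_v-e_vh_i).$$
Also $b_ih_i/2\ge\sigma T/\eta$. Applying Cauchy's inequality term by term, we find that for $v\in\mathcal S$ we may subtract $e_v\sigma T/\eta$ from the right side of (12), with $\sum n_vE_v$ still negligible.

Sum over $v$, and note that $\varepsilon\sigma/\eta=c_3/c_4$. From (8), (11) and the bound for the radii in Step 3 we obtain
$$-4mT\le(\text{negligible})+\theta\,\Delta^{O(1)}T-c_5(c_3/c_4)T,$$
where $c_5>0$ is the constant implied in (8). Fix $c_4$ so that $c_5c_3/c_4\ge4m+2$. For large $c_2$ and $T$, the negligible term is at most $T$. This proves (10).

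*Step 5: the product theorem.* Regard $G$ as a polynomial in the affine coordinates. Let $l_i(t_i)$ be the product of the leading coefficients in $x$ of the relations for $Y_i$. Each coordinate of $l_ix_i$ is integral over $\overline{\mathbb Q}[t_i]$. Hence $G_1=G\prod l_i^{d_i}$ is integral over $\overline{\mathbb Q}[t_1,\dots,t_m]$. Its norm $G_2$ is a nonzero polynomial in the $t_i$ and a product of at most $\Delta^m$ conjugates of $G_1$. The quotient $G_2/G_1$ is also integral, and so it is regular at the smooth point $P$. Thus $G_2$ has index at least $\theta$ at $t(P)$, with weights $1/d_i$.

Let $|t_i|_v\le\varrho$ with $\varrho\ge1$. The usual bound for the roots of a polynomial shows that $l_i$ and all conjugates of the coordinates of $l_ix_i$ have absolute value at most $\varrho^{n\Delta+1}\prod_f|f|_v$, times $\Delta^{O(1)}$ if $v\mid\infty$. Letting $\varrho\to\infty$ in one block, we see that $G_2$ has degree at most $\Lambda d_i$ in $t_i$, where $\Lambda=\Delta^m(n\Delta+1)$. Taking $\varrho=1$ in all blocks and using Cauchy's inequality, we see that $h(G_2)$ is negligible.

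Homogenize $G_2$ to multidegree $(\Lambda d_i)$. Its index is then at least $\theta/\Lambda\ge\Delta^{-O(1)}$, while $d_i/d_{i+1}\ge R/2$. For large $c_2$ and $T$, (H5) shows that some $t_i(P_i)$ lies on a variety $Z\subsetneq\mathbb P^{u_i}$ with
$$\deg Z\le\Delta^{O(1)},\qquad h(Z)\le\Delta^{O(1)}h_i/R.$$
By (H3), a nonzero polynomial in $t_i$ of the required degree and height vanishes on $Z$. It vanishes at $P_i$ but not on $Y_i$. □

We now return to $D$. Call $P\in\Gamma\setminus D$ *$e$-close* if $\lambda_{D,v}(P)\ge e_vh_D(P)$ for all $v$. The *level* of $P$ is the power $H$ of $2$ with
$$H\le h_A+h_D(P)<2H.$$

**Corollary** *For a weight $e$ of mass $\varepsilon\in(0,1]$, the $e$-close points have $O(\log(2/\varepsilon))$ different levels.*

**Proof:** Halving $e$, we may assume $\varepsilon\le1/2$. Use (2). The points with $\hat h(P-Q)<R(h_A+h(F))$ satisfy
$$h_A+\beta\le h_A+h_D(P)\ll R\,(h_A+\beta),$$
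so they have $O(\log R)$ levels. For the other points, the differences $P-Q$ satisfy (3) and lie in a group of rank at most $r+1$. By Proposition 1, their heights lie in $m-1$ intervals of the form $[y,Ry]$. This again gives $O(\log R)$ levels. □

### 3.3 Neighbouring approximations.

**Proposition 2** *Let $e$ have mass $\varepsilon\in(0,1]$. Let $Z$ be a set of $e$-close points of level $H$ and of diameter at most $\sqrt{\varepsilon H}$. Then either $\#Z\ll M$, or $Z$ is covered by $O(1)$ translates of abelian subvarieties $B\ne A$ of degree $O(1)$.*

**Proof:** A subset of $\Gamma$ of diameter at most $\sqrt{h_A}$ has at most $M$ elements. Hence $\#Z\ll M$ if $\varepsilon H\le c_6h_A$, where $c_6$ is a large constant.

Otherwise $h_D\ge H/2$ on $Z$. Split $Z$ into $O(1)$ parts $Z'$ of diameter at most $\sqrt{\varepsilon H/c_6}$. For $P_0,\dots,P_N\in Z'$ we have
$$\sum_vn_v\min_k\lambda_{F,v}(P_k-Q)\ge\varepsilon H/2,\qquad h_A+\sum_k\hat h(P_k-P_0)\le(N+1)\varepsilon H/c_6.$$
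For large $c_6$, Lemma 1(b) forces $\Theta$ to vanish on all of $(Z'-P_0)^N$.

Substitute points of $Z'-P_0$ for the arguments of $\Theta$ one at a time, as long as this can be done without making the form vanish identically. When the process stops, give the later arguments general values in $A$. This produces a form of degree $O(1)$ that vanishes on $Z'-P_0$ but not on $A$.

The uniform Mordell–Lang theorem of Gao, Ge and Kühne [11, Theorem 1.1] states that the points of $\Gamma$ on a subvariety of degree $O(1)$ are covered by $O(1)$ translates of abelian subvarieties contained in that subvariety. For fixed $A$ this is Rémond's theorem [18]. We may take the translates maximal, and then they have degree $O(1)$ by a lemma of Bogomolov (see [3, Lemma 2]). □

### 3.4 Counting the points.

Let $X$ be $S$-integral. For $v\notin S$ let $\lambda_v$ be the value of $\lambda_{D,v}$ on $X$, and put $\lambda=\sum_{v\notin S}n_v\lambda_v$.

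The points of $X$ with $\lambda\ge\varepsilon h_D(P)$ are $e$-close for a single weight of mass $\varepsilon$. Indeed, take $e_v=\varepsilon\lambda_v/\lambda$ outside $S$ and $e_v=0$ in $S$; if $\lambda=0$, any weight will do. The solutions of (1) are $e$-close for the weight of mass $\varepsilon$ concentrated at $v$. Consequently:

$(*)$ *There are $s+1$ weights of mass $1/(s+1)$ such that each point of $X$ is $e$-close for one of them.*

**Proof of Theorem 2.** Fix a weight $e$ of mass $\varepsilon$. By (2), the points of level $H$ have mutual distances $O(\sqrt H)$. They can therefore be split into $O(\varepsilon^{-r/2})$ sets of diameter at most $\sqrt{\varepsilon H}$. By hypothesis, a translate of a proper abelian subvariety contains at most $M$ points of $\Gamma$. Proposition 2 and the Corollary now show that the number of $e$-close points is
$$O\big(M\varepsilon^{-r/2}\log(2/\varepsilon)\big).$$
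This proves (i), since the mass of a weight is unchanged by extension of the field.

For (ii), the points with $\lambda\ge h_D(P)/2$ number $O(M)$. For any other point put $w_v(P)=n_v\lambda_{D,v}(P)/h_D(P)\le1$. Then
$$\sum_{v\in S}\max\Big\{0,\ w_v(P)-\frac1{4s}\Big\}\ge\frac14.$$
The number of these points is thus at most
$$4\sum_{v\in S}\int_{1/4s}^1\#\{P:w_v(P)\ge t\}\,dt\ \ll\ Ms\int_{1/4s}^1t^{-r/2}\log(2/t)\,dt.$$
This gives the three stated bounds. □

**Proof of Theorem 1.** Put $\varepsilon=1/(s+1)$. We shall apply Proposition 2 repeatedly on smaller and smaller cosets.

Only abelian subvarieties $B$ of degree $O(1)$ will occur. There are $O(1)$ of these: $B$ is determined by its norm endomorphism, which has length $O(1)$ for the integral positive definite Rosati form on ${\rm End}(A)$. Also $B$ meets its complementary subvariety in $O(1)$ points. The isogeny inequality and the lower bound for Faltings heights then give $h_{\rm Fal}(B)\le h_{\rm Fal}(A)+O(1)$. All the results above remain valid if $h_A$ is enlarged. Multiplying it by a constant, which multiplies $M$ by $O(1)$, we may use the same $h_A$ and $M$ for every $B$.

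*Restriction to cosets.* For each coset $Y$ of such a $B\neq0$ that meets $X$, fix $P_Y\in X\cap Y$. The divisor $(D-P_Y)|_B$ is numerically equivalent to $L|_B$. Transported to $Y$, its Néron functions are the $\lambda_{D,v}$ minus nonnegative constants. Let $h_Y$ be their weighted sum. Then $h_{Y'}\le h_Y$ on any smaller coset $Y'\subset Y$. Moreover, $(*)$, the Corollary and Proposition 2 apply to $X\cap Y$, with levels defined by $h_Y$.

Let $\pi_B$ be the orthogonal projection onto $V_B=(\Gamma\cap B)\otimes\mathbb R$. By (2) on $B$, we have $h_Y(z)=|z-Q_Y|^2+\beta_Y$ with $Q_Y\in Y(\overline K)$ and $\beta_Y\ge0$. The affine function $|z-Q|^2-|z-Q_Y|^2$ is constant on $(Y\setminus D)(\overline K)$. The differences of points of this set fill $B(\overline K)$, so $Q-Q_Y$ is orthogonal to $V_B$. Hence
$$|\pi_B(P-Q)|^2\le h_Y(P)\qquad(P\in X\cap Y).\tag{13}$$

*Chains.* For each $Y$, each of its $s+1$ weights $e$ and each level $H$, divide $P_Y+V_B$ into cubes of diameter $\sqrt{\varepsilon H}$. If $V_B=0$, there is just one cube. In each cube, cover the $e$-close points of $X\cap Y$ of level $H$ as in Proposition 2, either by $O(M)$ points or by $O(1)$ smaller cosets. Fix these coverings.

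Starting from $A$ and following the coverings, we attach to each $P\in X$ a chain
$$A=Y_0\supsetneq Y_1\supsetneq\dots\supsetneq Y_k=\{P\},\qquad Y_i=P+B_i,\qquad k\le\ell,$$
with levels $H_0\ge H_1\ge\dots\ge H_{k-1}$. Let $W_i$ be the orthogonal complement of $V_{B_{i+1}}$ in $V_{B_i}$, and let $y_i$ be the projection of $P-Q$ to $W_i$. Then $\sum\dim W_i\le r$, and $|y_i|^2\le2H_i$ by (13).

Define the *type* of $P$ to consist of:

- the flag $(B_0,\dots,B_k)$;
- for each $i<k$, the vector $y_i/\sqrt{H_i}$, rounded to a fixed grid of mesh $\sqrt\varepsilon$ in $W_i$;
- for each $i<k-1$, the ratio $H_{i+1}/H_i$ if it is at least $\varepsilon$, and otherwise only the fact that it is smaller.

The number of types is $O(\varepsilon^{-r/2}(\log2s)^{\ell-1})$.

*Points of one type.* Fix a type, and suppose that $Y_i$ is given. There are $s+1$ choices for the weight. For each of them the Corollary leaves $O(\log2s)$ choices for $H_i$.

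Once $H_i$ is chosen, the type determines each $y_j$ with $j\ge i$ up to $O(\sqrt{\varepsilon H_i})$. Indeed, either the recorded ratios determine $H_j$, or $H_j<\varepsilon H_i$. Thus
$$\pi_{B_i}(P-Q)=\sum_{j\ge i}y_j$$
is known to the same accuracy. Points of $X\cap Y_i$ differ by elements of $\Gamma\cap B_i$, so $P$ lies in one of $O(1)$ cubes. This leaves $O(1)$ choices for $Y_{i+1}$, or $O(M)$ choices at the last step.

Each type therefore belongs to $O(M(s\log2s)^\ell)$ points. Multiplying by the number of types proves Theorem 1. □

## 4 Comparison of the Theorems with earlier estimates

For $g=1$, Silverman [20] and Hindry and Silverman [12] obtained bounds of the shape $C^{1+r+s}$ for quasi-minimal equations, under restrictions on the $j$-invariant or the Szpiro ratio. The bounds of Evertse and Silverman [7] and the recent ones of Amoyal [1] are also exponential in $s$. These results are explicit in the rank, whereas we have not made the dependence of $c$ on $r$ explicit. Theorem 2 is stronger when $s$ is large. Farhi [10] gave quantitative forms of Faltings' approximation theorem for $g=1$. For $g\ge2$ and general $D$, we know of no earlier bound that is polynomial in $s$.

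Height bounds also yield counts, but these involve the size of the primes in $S$. This is the case for the bound in [17]. It remains the case under Vojta's conjecture with truncated counting function, of which a proof has been announced (see the introduction of [14]). That conjecture bounds the heights by $O(1+\sum_{v\in S}\log Nv)$, the sum being over the finite places. When $S$ consists of the first $s$ primes, counting lattice points then gives $O((s\log 2s)^{r/2})$. For simple $A$ and $r\ge2$, Theorem 2 reaches the same power of $s$ for every $S$, and makes no use of the conjecture.

We do not claim that the exponents in Theorem 1 and Theorem 2(ii) are optimal. The lower bound for the exponent given in [13] is $r/(r+2)$.

## 5 An example

Let $f\in\mathbb Z[x]$ be monic and squarefree of degree $2g+1$. Consider the equation
$$V^2+UW=f,\qquad U,V,W\in\mathbb Z_S[x],\tag{14}$$
with $U$ monic of degree $g$ and $\deg V<g$. By [16, Ch. IIIa], it defines an affine model of the complement of the theta divisor in the Jacobian $J$ of $y^2=f(x)$. By Theorem 1, its number of solutions is bounded by a polynomial in $s$.

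For $g=1$ we have $U=x-x_0$ and $V=y_0$, and (14) says that $y_0^2=f(x_0)$. The curve $y^2=x^3-172x+505$ treated in [17] has rank $4$. It therefore has $O(s^2\log2s)$ $S$-integral points.

For $g=2$, take
$$f=x^5-256x+256.$$
The substitution $x=4X$, $y=16(2Y-1)$ turns $y^2=f(x)$ into $Y^2-Y=X^5-X$, whose Jacobian has rank $3$ over $\mathbb Q$ [5]. The $2$-adic Newton polygon shows that $f$ is irreducible, and $f$ has exactly three real roots. Its Galois group is therefore $S_5$, and $J$ is geometrically simple by Zarhin's theorem [22]. By Theorem 2, equation (14) has
$$O(s^{3/2}\log2s)$$
solutions for every set $S$ of $s$ places of $\mathbb Q$ containing $\infty$, with an absolute implied constant.
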